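\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem,esint}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\B}{\mathsf B}
\newcommand{\Q}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Fractal uncertainty without orthogonal subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a fractal uncertainty principle for any two sets in $\R^d$ that quantitatively avoid pairs of orthogonal complements. This condition is also necessary for an estimate that is uniform under magnification. In the plane, and for line porous sets in any dimension, our exponent is doubly exponentially small in the porosity, and we show that two exponentials are needed. The main ingredient is a quantitative form of the watermelon theorem from analytic microlocal analysis.
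\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A fractal uncertainty principle (FUP) limits the mass that a function can place on one fractal when its Fourier transform is supported on another. Bourgain and Dyatlov \cite{BD} proved such an estimate for porous subsets of $\R$, and it has become a basic tool in quantum chaos \cite{DJ18,Dya}. In $\R^d$ there is an obstruction: Lebesgue measure on a subspace $V$ transforms into Lebesgue measure on $V^\perp$. Cohen \cite{Coh} obtained an FUP in every dimension by asking one of the two sets to avoid all lines. We show that it is enough to avoid the pairs $(V,V^\perp)$. Porosity along a subspace is defined in \S\ref{s:porosity}.

\begin{theorem}\label{t:main}
Let $0<\nu\le1/3$ and $0<h<1$, and let $\X,\Y\subset\R^d$ be measurable. Assume that for each linear subspace $V\subset\R^d$, including $\{0\}$ and $\R^d$,
\begin{itemize}
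\item $\X$ is $\nu$-porous along $V$ from scales $h$ to $1$, \textbf{or}
\item $\Y$ is $\nu$-porous along $V^\perp$ from scales $1$ to $h^{-1}$.
\end{itemize}
Then there is $\beta=\beta(\nu,d)>0$ such that for all $f\in L^2(\R^d)$
\begin{equation}\label{e:fup}
\supp\hat f\subset\Y\ \Longrightarrow\ \|f1_\X\|_2\le2h^\beta\|f\|_2.
\end{equation}
We may take $\beta=\exp(-\exp(\exp(\nu^{-C_d})))$. If $d\le2$, or if $\Y$ is $\nu$-porous on lines from scales $1$ to $h^{-1}$, we may take
\begin{equation}\label{e:double}
\beta=\exp(-\exp(\nu^{-C_d})).
\end{equation}
\end{theorem}

The hypothesis is symmetric in the two sets, and both may contain lines. For instance, fix $1\le k\le d$. The theorem applies if $\X$ is porous along all $k$-dimensional subspaces and $\Y$ is porous along all $(d+1-k)$-dimensional subspaces. The case $k=d$ is \cite[Theorem 1.1]{Coh}. In that case \eqref{e:double} removes one exponential from the bound of Jin, Zhang, and Zhang \cite{JZZ1}. No further exponential can be removed.

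\begin{theorem}\label{t:example}
Let $d\ge1$ and $0<\nu<c_d$. For a sequence of $h$ tending to $0$ there are
\begin{itemize}
\item $\X\subset[-1,1]^d$, $\nu$-porous on balls from scales $h$ to $1$,
\item $\Y\subset[-h^{-1},h^{-1}]^d$, $\nu$-porous on lines from scales $1$ to $h^{-1}$,
\end{itemize}
and a nonzero $f\in L^2(\R^d)$ with $\supp\hat f\subset\Y$ such that
\[
\|f1_\X\|_2\ge h^\beta\|f\|_2,\qquad\beta=\exp(-\exp(c_d/\nu)).
\]
\end{theorem}

So for the best exponent in the theorems of Bourgain--Dyatlov and Cohen, $\log\log(1/\beta)$ lies between two powers of $1/\nu$. We do not determine the sharp power. We also do not know whether \eqref{e:double} holds under the general hypothesis of Theorem \ref{t:main} when $d\ge3$.

\subsection{Porosity along subspaces and necessity}\label{s:porosity}
We call $\X\subset\R^d$ \emph{$\nu$-porous along $V$ from scales $\alpha_0$ to $\alpha_1$} if for all $x\in\R^d$ and $\alpha_0<R<\alpha_1$ there is $v\in V$ with
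\[
|v|\le R/2\quad\text{and}\quad\B_{\nu R}(x+v)\cap\X=\emptyset.
\]
Porosity along $\R^d$ is \emph{porosity on balls}, and porosity along every one dimensional subspace is \emph{porosity on lines}. Porosity along $V$ implies porosity along any larger subspace. Only the empty set is porous along $\{0\}$, so nonempty sets in Theorem \ref{t:main} are both porous on balls.

We now explain in what sense the hypothesis is necessary. For compact $\X,\Y\subset\R^d$ and $0<h<1$ put
\[
\mathcal N_h(\X,\Y)=\sup\bigl\{\|f1_{\X+\B_h}\|_2:\ \|f\|_2\le1,\ \supp\hat f\subset h^{-1}\Y+\B_1\bigr\}.
\]
A \emph{magnification} of $\X$ is a set $r^{-1}(\X-x)\cap[-1,1]^d$ with $x\in\R^d$ and $0<r\le1$. A subspace $V$ is a \emph{flat} of $\X$ if there are magnifications $\X_k$ with $\dist(v,\X_k)\to0$ for all $v\in V\cap\B_1$. A \emph{$V$-disc} is a translate of $V\cap\B_\rho$ for some $\rho>0$.

\begin{theorem}\label{t:iff}
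Let $\X,\Y\subset\R^d$ be nonempty and compact.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $\mathcal N_h^*$ be the supremum of $\mathcal N_h(\X',\Y')$ over all magnifications $\X'$ of $\X$ and $\Y'$ of $\Y$. If some $V$ is a flat of $\X$ and $V^\perp$ is a flat of $\Y$, then $\mathcal N_h^*\ge c_d$ for all $h$. Otherwise $\mathcal N_h^*\le Ch^\beta$ for some $C,\beta>0$.
\item Suppose $\X$ and $\Y$ are self-similar sets, each generated by homotheties satisfying the open set condition. If for some $V$ the set $\X$ contains a $V$-disc and $\Y$ contains a $V^\perp$-disc, then $\inf_h\mathcal N_h(\X,\Y)>0$. Otherwise $\mathcal N_h(\X,\Y)\le Ch^\beta$ for some $C,\beta>0$.
\end{enumerate}
\end{theorem}

For example, every segment in the equilateral Sierpinski gasket is parallel to one of its three sides, and no two sides are perpendicular. Hence the gasket has an FUP with itself, although it is not porous on lines. It has no FUP with its rotation by a right angle.

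\subsection{Prior work on higher dimensional fractal uncertainty}
Han and Schlag \cite{HS} extended the method of \cite{BD} to Fourier supports that are products, and reduced the general problem to the construction of damping functions. Cohen \cite{Coh} constructed these for line porous sets by proving a Beurling--Malliavin theorem in $\R^d$. Kim and Miller \cite{KM} applied his result to hyperbolic manifolds. For regular sets, Cladek and Tao \cite{CT} treated dimensions near $d/2$ when $d$ is odd. Backus, Leng, and Tao \cite{BLT} improved on the volume bound under a nonorthogonality condition, in the range where the two dimensions sum to less than $d$.

The role of orthogonal lines is discussed in Dyatlov's survey \cite[\S6]{Dya}. For \emph{discrete} Cantor sets, orthogonal subspaces are known to be the only obstruction. This is due to Cohen \cite{CohD} in the plane, to Jin, Zhang, and Zhang \cite{JZZ2} for anisotropic planar sets, and to Li and Zhang \cite{LZ} in all dimensions. Those proofs count torsion points on algebraic varieties. Theorem \ref{t:iff}(b) is their continuous counterpart, and Theorem \ref{t:main} answers the problem, raised in \cite[\S1.1]{LZ}, of finding an FUP in $\R^d$ with symmetric hypotheses.

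Explicit exponents were obtained by Jin and Zhang \cite{JZ} for $d=1$. In the setting of \cite{Coh}, the bound of \cite{JZZ1} is
\[
\beta=\exp\Bigl[-\exp\Bigl((C_d\nu^{-2}|\log\nu|)^{C_d\nu^{-1}|\log\nu|}\Bigr)\Bigr].
\]
In the other direction, Dyatlov and Jin \cite{DJ17} found discrete Cantor sets whose exponent is exponentially small in a power of the base.

\subsection{Outline of the proof of fractal uncertainty}
As in \cite{BD}, we show that a fixed fraction of the mass of $f$ lies in the holes of $\X$ at each scale, and then iterate. Our proof of the single scale estimate is different and uses no damping functions.

The microlocal form of Holmgren's theorem says that the exterior normals to the support of a distribution lie in its analytic wave front set. Kashiwara's watermelon theorem is a refinement of this. See \cite[\S\S8.5, 9.6]{Hor} and \cite{Sjo}, and see \cite{CDR} for a quantitative use in inverse problems. We adapt the proof by Gaussian transforms and subharmonic functions to show that, at a suitable scale, the normals to an approximate support of $f$ lie close to the Fourier support.

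Given $a>0$, we say $(\X',\Y')$ \emph{carries an $a$-normal bundle} if there is a compact set $S$ with $0\in S\subset\overline\B_6$ such that
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $S\subset\X'+\B_a$,
\item\label{N2} $z-x\in\Y'+\B_a$ whenever $|z|\le1$ and $x$ is a nearest point of $S$ to $z$.
\end{enumerate}

\begin{proposition}\label{p:analytic}
Let $0<\eta<c_d$ and $\Lambda=\exp(\eta^{-d-1})$. Suppose a nonzero $f\in L^2(\R^d)$ satisfies
\[
\supp\hat f\subset\Y+\B_1,\qquad\|f\|_{L^2(\R^d\setminus(\X+\B_\eta))}\le e^{-\Lambda}\|f\|_2.
\]
Then there are $p,q\in\R^d$ and $L\in[\eta^{-4},\Lambda]$ such that $(\X-p,\,L^{-1}(\Y-q))$ carries a $25\eta^{1/6}$-normal bundle.
\end{proposition}

The nearest point map of $S$ is the gradient of a convex function. On some small ball it is therefore close to an affine map with a symmetric matrix, and the eigenspaces of that matrix give $V$ and $V^\perp$.

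\begin{proposition}\label{p:geometric}
Let $0<\nu\le1/3$ and suppose $(\X',\Y')$ carries an $a$-normal bundle. Below, porosity means $\nu$-porosity from scales $a$ to $1$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $a\le\exp(-\nu^{-C_d})$, there is a subspace $V$ such that $\X'$ is not porous along $V$ and $\Y'$ is not porous along $V^\perp$.
\item If $a\le\nu^2/4$ and $\X'$ is porous on balls, then $\Y'$ is not porous on lines.
\item If $d=2$, the conclusion of (a) holds for $a\le c\nu^5$, where $c>0$ is absolute.
\end{enumerate}
\end{proposition}

\subsection{Outline of the paper}
We prove Proposition \ref{p:analytic} in \S\ref{s:analytic} and Proposition \ref{p:geometric} in \S\ref{s:geometric}. In \S\ref{s:finish} we deduce Theorems \ref{t:main} and \ref{t:iff}. The examples of Theorem \ref{t:example} are constructed in \S\ref{s:example}, which is independent of the other sections.

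\subsection{Notation}
Our Fourier transform is $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$. The open ball of radius $r$ about $x$ is $\B_r(x)$, and $\B_r=\B_r(0)$. The constants $c_d,C_d>0$ depend only on $d$ and can vary between occurrences. We write $A\lesssim B$ for $A\le C_dB$. Since $\nu\le1/3$, constant factors can be absorbed into powers $\nu^{-C_d}$.

\section{Frequencies from normal vectors}\label{s:analytic}
In this section we prove Proposition \ref{p:analytic}. Throughout, $\eta$ is small in terms of $d$, and
\[
\lambda_j=\eta^{-4(j+1)},\qquad j\ge0.
\]

\subsection{Gaussian extensions}
For $\lambda\ge1$ and $z\in\C^d$ let $g_\lambda(z)=\lambda^{d/2}\exp(-\pi\lambda\sum z_k^2)$. On $\R^d$ this is a probability density with Fourier transform $e^{-\pi|\xi|^2/\lambda}$. For $x,y\in\R^d$ and $D\ge0$,
\begin{equation}\label{e:tail}
|g_\lambda(x+iy)|=e^{\pi\lambda|y|^2}g_\lambda(x),\qquad
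\|g_\lambda\|_{L^2(\R^d\setminus\B_D)}\le\lambda^{d/2}e^{-\pi(\lambda-1)D^2}.
\end{equation}
If $\mu\ge\eta^{-4}$ then $\eta^2\mu\ge\mu^{1/2}$, and so
\begin{equation}\label{e:small}
2\mu^{d/2}e^{-\pi(\mu-1)\eta^2}<e^{-\eta^2\mu}.
\end{equation}

Let $\|f\|_2\le1$. The function $F_\lambda=f*g_\lambda$ is entire and has norm at most $1$ in $L^2(\R^d)$. For $\lambda<\lambda'$ we have
\begin{equation}\label{e:semigroup}
F_\lambda=F_{\lambda'}*g_\mu\quad\text{on }\C^d,\qquad\mu^{-1}=\lambda^{-1}-(\lambda')^{-1}.
\end{equation}
Completing the square in the Fourier inversion formula gives
\[
|F_\lambda(x+iy)|\le e^{\pi\lambda|y|^2}\int|\hat f(\xi)|\,e^{-\pi|\xi+\lambda y|^2/\lambda}\,d\xi.
\]
By Cauchy--Schwarz and \eqref{e:tail},
\begin{equation}\label{e:fourier}
|F_\lambda(x+iy)|\le\lambda^{d/2}\exp\bigl(\pi\lambda|y|^2-\pi(\lambda-1)\dist(-y,\lambda^{-1}\supp\hat f)^2\bigr).
\end{equation}

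\subsection{Localizing in phase space}
We first replace $f$ by a function that has definite size at the origin.

\begin{lemma}\label{l:localize}
Under the hypotheses of Proposition \ref{p:analytic}, there are $p,q\in\R^d$ and $f_*\in L^2(\R^d)$ with
\begin{gather*}
\|f_*\|_2\le1,\qquad|(f_**g_{\lambda_0})(0)|\ge\eta^d,\\
\supp\hat f_*\subset\Y-q+\B_2,\qquad\|f_*\|_{L^2(\R^d\setminus(\X-p+\B_{2\eta}))}\le e^{-\Lambda}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix a real Schwartz function $\chi$ with $\supp\hat\chi\subset\B_1$ and $\chi\ge1$ on $\B_1$. Let $\psi\in C_c^\infty(\B_\eta)$ be even and nonnegative, with $\int\psi=1$ and $\|\psi\|_2^2\lesssim\eta^{-d}$. For $k\in L^2(\R^d)$ put
\[
T_{p,q}k=\psi*\bigl(\chi(x)e^{-2\pi iq\cdot x}k(x+p)\bigr).
\]
Plancherel's theorem and Fubini's theorem give
\begin{align*}
\iint\|T_{p,q}k\|_2^2\,dp\,dq&=\|\chi\|_2^2\|\psi\|_2^2\|k\|_2^2\lesssim\eta^{-d}\|k\|_2^2,\\
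\iint|(T_{p,q}f*g_{\lambda_0})(0)|^2\,dp\,dq&=\|\chi\cdot(\psi*g_{\lambda_0})\|_2^2\|f\|_2^2\ge c_d\|f\|_2^2.
\end{align*}
The last inequality holds because $\int_{\B_1}\psi*g_{\lambda_0}\ge1/2$. Let $k$ be $f$ times the indicator of $\R^d\setminus(\X+\B_\eta)$, and set
\[
A(p,q)=\|T_{p,q}f\|_2^2+e^{2\Lambda}\|T_{p,q}k\|_2^2.
\]
Then $\iint A\lesssim\eta^{-d}\|f\|_2^2$. As $\eta$ is small, some $(p,q)$ satisfies
\[
A(p,q)<\eta^{-2d}|(T_{p,q}f*g_{\lambda_0})(0)|^2.
\]
In particular $T_{p,q}f\ne0$. Take $f_*=A(p,q)^{-1/2}T_{p,q}f$. Its Fourier support is as claimed, and the last estimate follows because $T_{p,q}f=T_{p,q}k$ outside $\X-p+\B_{2\eta}$.
\end{proof}

\subsection{Stabilizing the support}
From now on $F_\lambda=f_**g_\lambda$. The set on which $F_\lambda$ is not exponentially small plays the role of the support of $f_*$. It changes with $\lambda$, but it can acquire new pieces only a bounded number of times.

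\begin{lemma}\label{l:stable}
There are $\lambda\in[\eta^{-5},\Lambda]$ and a compact set $S$ with
\[
0\in S\subset\overline\B_6\cap(\X-p+\B_{3\eta})
\]
such that $u=(\pi\lambda)^{-1}\log|F_\lambda|$ and $\Sigma=\lambda^{-1}\supp\hat f_*$ have the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Each point of $S$ is within $2\eta$ of some $w\in\R^d$ with $u(w)\ge-\eta$.
\item $u(x+iy)\le|y|^2-\dist(x,S)^2+\eta$ for $|x|\le3$ and $|y|\le1$.
\item $u(x+iy)\le|y|^2-\dist(-y,\Sigma)^2+\eta$ for $x\in\R^d$ and $|y|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the compact sets
\[
S_j=\{x\in\overline\B_6:\ |F_{\lambda_j}(x)|\ge e^{-\eta^2\lambda_j}\},\qquad U_j=S_0\cup\dots\cup S_j.
\]
We have $0\in S_0$ by Lemma \ref{l:localize}. Call $j$ \emph{bad} if $S_{j+1}$ contains a point at distance more than $\eta$ from $U_j$. Choosing one such point for each bad $j$ gives an $\eta$-separated subset of $\overline\B_6$. So some $j\le(13/\eta)^d$ is not bad. Fix this $j$, note that $\lambda_{j+1}\le\Lambda$, and set
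\[
S=U_{j+1},\qquad\lambda=\eta^{-1}\lambda_j=\eta^3\lambda_{j+1}.
\]

Suppose $\dist(x,\X-p)\ge3\eta$ and $i\le j+1$. Split $f_*$ into its parts inside and outside $\X-p+\B_{2\eta}$. By \eqref{e:tail} and \eqref{e:small},
\[
|F_{\lambda_i}(x)|\le\lambda_i^{d/2}\bigl(e^{-\pi(\lambda_i-1)\eta^2}+e^{-\Lambda}\bigr)<e^{-\eta^2\lambda_i}.
\]
Thus $x\notin S_i$, and $S\subset\X-p+\B_{3\eta}$.

(a) Each point of $S$ is within $\eta$ of some $x'\in S_i$ with $i\le j$. By \eqref{e:semigroup}, $F_{\lambda_i}=F_\lambda*g_\mu$ with $\mu\ge\lambda_i$. Hence
\[
e^{-\eta^2\lambda_i}\le|F_{\lambda_i}(x')|\le\max_{|w-x'|\le\eta}|F_\lambda(w)|+\mu^{d/2}e^{-\pi(\mu-1)\eta^2}.
\]
By \eqref{e:small} the maximum is at least $\frac12e^{-\eta^2\lambda_i}\ge e^{-\pi\eta\lambda}$.

(b) Now write $F_\lambda=F_{\lambda_{j+1}}*g_\mu$, where $\lambda\le\mu\le(1+2\eta^3)\lambda$. Let $D=\dist(x,S)\le|x|\le3$. All points of $S$ and of $\R^d\setminus\overline\B_6$ are at distance at least $D$ from $x$. At all other points $|F_{\lambda_{j+1}}|<e^{-\eta^2\lambda_{j+1}}=e^{-\lambda/\eta}$. So \eqref{e:tail} gives
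\begin{align*}
|F_\lambda(x+iy)|&\le e^{\pi\mu|y|^2}\bigl(\mu^{d/2}e^{-\pi(\mu-1)D^2}+e^{-\lambda/\eta}\bigr)\\
&\le2\mu^{d/2}e^{\pi\mu|y|^2-\pi(\mu-1)D^2}.
\end{align*}
Take logarithms and use $\lambda\ge\eta^{-5}$.

(c) Applying \eqref{e:fourier} at a point $w$ from (a) shows $\dist(0,\Sigma)\le1$. The distance in \eqref{e:fourier} is therefore at most $2$ for $|y|\le1$, and (c) follows by taking logarithms.
\end{proof}

\subsection{Proof of Proposition \ref{p:analytic}}
We need a quantitative Hopf lemma.

\begin{lemma}\label{l:hopf}
Let $0<r\le1$ and let $v$ be subharmonic near the half disc $\Omega=\{\zeta\in\C:\Re\zeta\ge0,\ |\zeta|\le r\}$. Let $I\subset[-r/4,r/4]$ be a closed interval of length $b$, and let $m\ge0$. If $v\le M$ on $\Omega$ and $v\le M-m$ on $iI$, then
\[
v(\kappa)\le M-mb\kappa\qquad\text{for }0<\kappa\le r/4.
\]
\end{lemma}

\begin{proof}
The function
\[
H(\zeta)=\frac1\pi\int_I\frac{\Re\zeta}{|\zeta-it|^2}\,dt-\frac{2b\Re\zeta}{\pi r^2}
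\]
is harmonic for $\Re\zeta>0$. Its upper limits on $\partial\Omega$ are at most $1$ on $iI$ and at most $0$ elsewhere. On the circular arc this is because $|\zeta-it|\ge3r/4$. The maximum principle gives $v+mH\le M$ in the interior. Finally $|\kappa-it|^2\le r^2/8$ for $t\in I$, so $H(\kappa)\ge6b\kappa/(\pi r^2)\ge b\kappa$.
\end{proof}

Take $S$, $\lambda$, $u$, $\Sigma$ from Lemma \ref{l:stable} and put $L=\lambda/8$. Property \ref{N1} is already known. For \ref{N2}, let $|z|\le1$ and let $x\in S$ be a nearest point. Write $z-x=rN$ with $|N|=1$ and $r\ge0$. Since $0\in S$ we have $r\le1$ and $|x|\le2$. We claim that
\begin{equation}\label{e:claim}
b:=\dist(rN/8,\Sigma)<3\eta^{1/6}.
\end{equation}
This proves the proposition, since $8\Sigma\subset L^{-1}(\Y-q)+\B_{2/L}$ and $2/L\le\eta^{1/6}$.

Choose $w\in\R^d$ with $|w-x|\le2\eta$ and $u(w)\ge-\eta$. By Lemma \ref{l:stable}(c), $\dist(0,\Sigma)\le\sqrt{2\eta}$, so $b\le r/8+\sqrt{2\eta}$. We may assume $b\ge3\sqrt\eta$, and then $b\le r/4$. Set $\kappa=b^3/8\le r/4$ and consider the subharmonic function
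\[
v(\zeta)=u\bigl(w+(\zeta-\kappa)N\bigr)+\Re\bigl((\zeta-\kappa)^2\bigr).
\]
For $\zeta\in\Omega$ write $\zeta-\kappa=\sigma+i\tau$. Then $-\kappa\le\sigma\le r$, $|\tau|\le1$, and $|w+\sigma N|\le3$. Lemma \ref{l:stable}(b) gives
\[
v(\zeta)\le\sigma^2-\dist(w+\sigma N,S)^2+\eta.
\]
For $0\le\sigma\le r$ we have $\dist(x+\sigma N,S)=\sigma$, so the right side is at most $5\eta$. For $\sigma<0$ it is at most $\kappa^2+\eta$. Hence $v\le M:=\kappa^2+5\eta$ on $\Omega$.

Let $I$ be the interval of length $b$ centered at $-r/8$. It lies in $[-r/4,r/4]$, and $\dist(-\tau N,\Sigma)\ge b/2$ for $\tau\in I$. By Lemma \ref{l:stable}(c), $v\le\kappa^2+\eta-b^2/4$ on $iI$. Lemma \ref{l:hopf} now yields
\[
-\eta\le u(w)=v(\kappa)\le\kappa^2+5\eta-\frac{b^3\kappa}4=5\eta-\frac{b^6}{64}.
\]
Thus $b^6\le384\eta$, which proves \eqref{e:claim}. \qed

\section{Orthogonal discs from nearest points}\label{s:geometric}
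In this section we prove Proposition \ref{p:geometric}.

\subsection{Differentiating convex functions}
The next lemma is a quantitative form of Alexandrov's theorem, proved by the usual energy increment method. Recall that the distributional Hessian of a convex function is a Radon measure with values in the positive semidefinite matrices \cite[\S6.3]{EG}.

\begin{lemma}\label{l:alex}
Let $\varphi:\R^d\to\R$ be convex and $6$-Lipschitz, and let $0<\eps\le1/2$. There are a ball $\B_\rho(z_0)\subset\B_1$ with $\rho\ge\exp(-\eps^{-C_d})$, a vector $x_0$, and a symmetric matrix $0\le P\le C_dI$ such that
\[
\fint_{\B_\rho(z_0)}|\nabla\varphi(z)-x_0-P(z-z_0)|\,dz\le\eps\rho.
\]
\end{lemma}

\begin{proof}
Let $\tau=c_d\eps\le1/8$ and $K=\lceil\tau^{-2}\rceil$. For a half-open cube $\Q$ put
\[
P_\Q=\frac{(D^2\varphi)(\Q)}{|\Q|},\qquad\Theta(\Q)=\log\det(I+P_\Q)\ge0.
\]
Let $\Q_0$ be the cube of side $d^{-1/2}$ centered at $0$. Testing $\Delta\varphi$ against a cutoff shows $\Theta(\Q_0)\lesssim1$. Given $\Q_n$, divide it into $K^d$ equal cubes and let $\Q_{n+1}$ be one that minimizes $\Theta$.

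For a subcube $\Q'$ of $\Q=\Q_n$, let $e_i(\Q')>-1$ be the eigenvalues of
\[
(I+P_\Q)^{-1/2}(P_{\Q'}-P_\Q)(I+P_\Q)^{-1/2}.
\]
Write $\mathbb E$ for the average over the $K^d$ subcubes. Since $\mathbb EP_{\Q'}=P_\Q$,
\begin{equation}\label{e:increment}
0\le\mathbb E\sum_i\bigl(e_i-\log(1+e_i)\bigr)=\Theta(\Q_n)-\mathbb E\,\Theta(\Q')\le\Theta(\Q_n)-\Theta(\Q_{n+1}).
\end{equation}
So $\Theta(\Q_n)$ is nonincreasing, and $P_{\Q_n}\le C_dI$ for all $n$. For some $n\lesssim\tau^{-2}$ the right side of \eqref{e:increment} is at most $\tau^2$. Fix this $n$ and put $\Q=\Q_n$, $P=P_\Q$. We have $t-\log(1+t)\ge c\min(t^2,|t|)$ for $t>-1$, so Cauchy--Schwarz gives
\begin{equation}\label{e:children}
\mathbb E\,|P_{\Q'}-P|\lesssim\tau.
\end{equation}

Let $z_0$ and $\ell$ be the center and side of $\Q$. Replacing $\varphi$ by $\ell^{-2}\varphi(z_0+\ell z)$ preserves the averaged Hessians, so we may assume $\Q$ is the unit cube centered at $0$. Let $G(z)=\nabla\varphi(z)-Pz$. The measure $DG=D^2\varphi-P\,dz$ has total variation $\lesssim1$ on $\Q$, because $D^2\varphi$ is positive semidefinite. By \eqref{e:children}, $\sum_{\Q'}|DG(\Q')|\lesssim\tau$.

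Let $\chi_\tau$ be a standard mollifier supported in $\B_\tau$. In the integral $DG*\chi_\tau$, replace the integration variable in each $\Q'$ by the center of $\Q'$. This gives
\[
\|D(G*\chi_\tau)\|_{L^1(\B_{1/4})}\lesssim\sum_{\Q'}|DG(\Q')|+K^{-1}\|\nabla\chi_\tau\|_1\,|DG|(\Q)\lesssim\tau.
\]
Also $\|G-G*\chi_\tau\|_{L^1(\B_{1/4})}\lesssim\tau|DG|(\Q)\lesssim\tau$. By Poincar\'e's inequality, $G$ is within $C_d\tau$ of a constant in $L^1(\B_{1/4})$. Undoing the rescaling proves the lemma with $\rho=\ell/4=d^{-1/2}K^{-n}/4$.
\end{proof}

\subsection{Proof of Proposition \ref{p:geometric}(a)}
Let $S$ satisfy \ref{N1} and \ref{N2}. The function
\[
\varphi(z)=\max_{x\in S}\bigl(z\cdot x-\tfrac12|x|^2\bigr)=\tfrac12\bigl(|z|^2-\dist(z,S)^2\bigr)
\]
is convex and $6$-Lipschitz. Where it is differentiable, $\nabla\varphi(z)$ is the nearest point of $S$ to $z$. So for almost every $z\in\B_1$,
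\begin{equation}\label{e:split}
\nabla\varphi(z)\in\X'+\B_a,\qquad z-\nabla\varphi(z)\in\Y'+\B_a.
\end{equation}
Let $\theta=c_d\nu$ and apply Lemma \ref{l:alex} with $\eps=\theta^{d+1}$. By the hypothesis on $a$ we have $a\le\nu\rho/8$.

For $|w|\le\rho/2$, the ball $\B_{\theta\rho}(z_0+w)$ occupies a fraction $\theta^d$ of $\B_\rho(z_0)$. It therefore contains a point $z$ satisfying \eqref{e:split} and $|\nabla\varphi(z)-x_0-P(z-z_0)|\le\theta\rho$. If $c_d$ is small, it follows that
\begin{equation}\label{e:discs}
\dist(x_0+Pw,\X')<\frac{\nu\rho}2,\qquad\dist\bigl(z_0-x_0+(I-P)w,\Y'\bigr)<\frac{\nu\rho}2.
\end{equation}
Let $V$ be the sum of the eigenspaces of $P$ with eigenvalue at least $1/2$. Since $P$ is symmetric, $V^\perp$ is the sum of the other eigenspaces. Every $v\in V$ with $|v|\le\rho/4$ equals $Pw$ for some $|w|\le\rho/2$. Every $v\in V^\perp$ with $|v|\le\rho/4$ equals $(I-P)w$ for some $|w|\le\rho/2$. By \eqref{e:discs}, both porosity conditions fail at the scale $R=\rho/2\in(a,1)$. \qed

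\subsection{Proof of Proposition \ref{p:geometric}(b)}
Porosity on balls at scale $1/2$ gives a point $z$ with $|z|\le1/4$ and $\dist(z,\X')\ge\nu/2$. Let $x$ be a nearest point of $S$ to $z$. By \ref{N1} and $0\in S$, the distance $r=|z-x|$ lies in $[\nu/4,1/4]$. The point $x$ is nearest to every point of the segment $[x,z]\subset\B_1$. By \ref{N2}, the segment $[0,z-x]$ lies in $\Y'+\B_a$. Since $a\le\nu r$, the set $\Y'$ is not porous along $\R(z-x)$. \qed

\subsection{Proof of Proposition \ref{p:geometric}(c)}
Suppose there is no such $V$. The sets $\X',\Y'$ are nonempty, so both are porous on balls. Take $x,z,r$ from the proof of (b). That proof shows that $\Y'$ is not porous along $\R(z-x)$, so $\X'$ is porous along $(z-x)^\perp$.

Use orthonormal coordinates $(y_1,y_2)$ centered at $x$ in which $z=(0,r)$, and let $\rho=\nu r/16$. Since $S$ misses $\B_r(z)$,
\[
y_2\le|y|^2/(2r)\le\nu\rho/16\qquad\text{on }S\cap[-\rho,\rho]^2.
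\]
By porosity and \ref{N1}, there is $b\in[0,\rho]$ such that $\B_{\nu\rho/2}((b,0))$ misses $S$. Put $\Q=[-\rho,b]\times[-\rho,\rho]$.

For $t\in[\nu/8,\nu/4]$, let $y$ maximize $ty_1+y_2$ over $S\cap\Q$. The maximum is nonnegative, since $(0,0)\in S\cap\Q$. Hence $|y_2|\le\nu\rho/4$ and $y_1\ge-\rho/2$. As $y$ lies outside the hole, also $y_1\le b-\nu\rho/4$. Thus $\B_{\nu\rho/4}(y)\subset\Q$.

Let $N_t$ be the unit vector in the direction $(t,1)$. By maximality, $\B_s(y+sN_t)$ misses $S$ for $0<s\le\nu\rho/8$, so $y$ is a nearest point to $y+sN_t$. The latter point is within $1/2$ of $x$, and so lies in the original unit ball. By \ref{N2}, $\Y'+\B_a$ contains the sector
\[
\{sN_t:\ 0<s\le\nu\rho/8,\ \nu/8\le t\le\nu/4\}.
\]
This sector contains a closed ball of diameter $R\ge c'\nu^4$ with $c'>0$ absolute. For $a\le c'\nu^5$ this contradicts the porosity of $\Y'$ on balls. \qed

\section{Finishing the proof of the main theorem}\label{s:finish}

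\subsection{A single scale estimate}
\begin{proposition}\label{p:single}
There is $\delta=\delta(\nu,d)\in(0,c_d)$ with the following property. If $\X,\Y$ satisfy the hypothesis of Theorem \ref{t:main} with $h=\delta$, then for $f\in L^2(\R^d)$
\[
\supp\hat f\subset\Y+\B_1\ \Longrightarrow\ \|f\|_{L^2(\R^d\setminus(\X+\B_\delta))}\ge e^{-1/\delta}\|f\|_2.
\]
We may take $1/\delta\le\exp(\exp(\nu^{-C_d}))$ in general. We may take $1/\delta\le\exp(\nu^{-C_d})$ if $d\le2$ or if $\Y$ is $\nu$-porous on lines from scales $1$ to $1/\delta$.
\end{proposition}

\begin{proof}
Let $a=\exp(-\nu^{-C_d})$ in the general case and $a=c_d\nu^5$ in the two special cases. Set $\eta=(a/25)^6$ and $1/\delta=\Lambda=\exp(\eta^{-d-1})$. Note that $\delta<\eta<a$.

If the estimate fails, Proposition \ref{p:analytic} shows that $\X'=\X-p$ and $\Y'=L^{-1}(\Y-q)$ carry an $a$-normal bundle. We have $1/L<a$ and $\Lambda/L\ge1$. So for each $V$, either $\X'$ is $\nu$-porous along $V$ or $\Y'$ is $\nu$-porous along $V^\perp$, from scales $a$ to $1$. This contradicts Proposition \ref{p:geometric}(a), or (c) if $d=2$. In the line porous case, which includes $d=1$, the choice $V=\R^d$ shows that $\X'$ is porous on balls, and we contradict (b).
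\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We follow the iteration of \cite{BD}. Let $\kappa=e^{-1/\delta}$, $M=C_d\delta^{-1}\kappa^{-2}$, and $r_j=M^{-j}$. Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\supp\hat\chi\subset\B_{1/2}$. Write $\chi_r(x)=r^{-d}\chi(x/r)$ and set
\[
\psi_j=1_{\X+\B_{\delta r_j/2}}*\chi_{r_{j+1}},\qquad\eps=\int_{|x|\ge\delta M/2}\chi.
\]
If the constant in $M$ is large, then $\eps\le\kappa^2/16$. We have $0\le\psi_j\le1$, and
\[
\psi_j\ge1-\eps\ \text{ on }\X,\qquad\psi_j\le\eps\ \text{ off }\X+\B_{\delta r_j},\qquad\supp\hat\psi_j\subset\B_{M^{j+1}/2}.
\]
Let $\supp\hat f\subset\Y$ and $f_j=\psi_0\cdots\psi_{j-1}f$. Then $\supp\hat f_j\subset\Y+\B_{M^j}$.

Let $n=\lfloor\log(1/h)/\log M\rfloor$. For $j<n$ we have $\delta r_j\ge h$, so Proposition \ref{p:single} applies to the sets $r_j^{-1}\X$, $r_j\Y$ and the function $f_j(r_jx)$. It shows that at least a fraction $\kappa^2$ of $\|f_j\|_2^2$ comes from outside $\X+\B_{\delta r_j}$. Therefore
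\[
\|f_{j+1}\|_2^2\le\bigl(1-(1-\eps^2)\kappa^2\bigr)\|f_j\|_2^2\le e^{-\kappa^2/2}\|f_j\|_2^2.
\]
On $\X$ we have $|f_n|\ge(1-\eps)^n|f|\ge e^{-n\kappa^2/8}|f|$. Hence
\[
\|f1_\X\|_2\le e^{-n\kappa^2/8}\|f\|_2\le2h^\beta\|f\|_2,\qquad\beta=\frac{\kappa^2}{8\log M}\ge e^{-3/\delta}.
\]
The bounds on $\delta$ give the stated exponents. \qed

\subsection{Proof of Theorem \ref{t:iff}}
We start with the lower bounds. Suppose that for some $0<\rho\le1$,
\[
x_0+(V\cap\B_\rho)\subset\X+\B_{h/2},\qquad\xi_0+(V^\perp\cap\B_\rho)\subset\Y+\B_{h/2}.
\]
Fix functions $\phi_1$ on $V$ and $\phi_2$ on $V^\perp$ that are nonzero at the origin and whose Fourier transforms are smooth and supported in $\B_{1/2}$. For $v\in V$ and $w\in V^\perp$ let
\[
f(x_0+v+w)=e^{2\pi i\xi_0\cdot(v+w)/h}\phi_1(v)\,\phi_2(\rho w/h).
\]
Then $\supp\hat f\subset h^{-1}\Y+\B_1$. The region $|v|<\rho$, $|w|<h/2$ lies in $\X+\B_h$ and carries a fraction of $\|f\|_2^2$ that is independent of $h$. So $\mathcal N_h(\X,\Y)\ge c(\rho,d)$. This gives the lower bound in (b). It also gives the one in (a), since for each $h$ we can choose magnifications satisfying the two inclusions with $\rho=1$.

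Now suppose there is no pair of flats $V,V^\perp$. We claim that for some $\nu\in(0,1/3]$ and every $V$, either $\X$ is $\nu$-porous along $V$ or $\Y$ is $\nu$-porous along $V^\perp$, from scales $0$ to $1$. If not, let $V_k$ be a counterexample for $\nu=1/k$. Then there are $x_k$ and $r_k<1/2$ such that $V_k\cap\B_1$ lies within $2/k$ of $r_k^{-1}(\X-x_k)$, and likewise for $V_k^\perp$ and $\Y$. A subsequence of the $V_k$ converges to a flat $V$ of $\X$ such that $V^\perp$ is a flat of $\Y$. This proves the claim.

The claimed property passes to magnifications. If a pair $\X,\Y$ has it and $s=2/\nu$, then $s(\X+\B_h)$ and $s^{-1}(h^{-1}\Y+\B_1)$ satisfy the hypothesis of Theorem \ref{t:main} with $\nu/2$ and $s^2h$ in place of $\nu$ and $h$, provided $s^2h<1$. So $\mathcal N_h\le2(s^2h)^\beta$, and this is trivial when $s^2h\ge1$. This proves (a).

For (b) it remains to show that a self-similar set $\X$ with flat $V$ contains a $V$-disc. By the open set condition, each magnification of $\X$ is covered by a bounded number of sets $t\X+b$, with $t$ in a fixed compact subset of $(0,1]$ and $b$ bounded; see \cite[Lemma 9.2 and the proof of Theorem 9.3]{Fal}. Passing to a subsequence, we cover $V\cap\B_1$ by finitely many homothetic copies of $\X$. By Baire's theorem one of them contains a $V$-disc. \qed

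\section{Porous sets with doubly exponentially small exponent}\label{s:example}
In this section we prove Theorem \ref{t:example}. Over a block of about $1/\nu$ dyadic scales, a $\nu$-porous set can keep most of its measure. We impose smallness on the holes one block at a time and count dimensions. The count is modeled on that for frustration-free spin chains \cite{MFG}, which is related to the quantum Lov\'asz local lemma \cite{AKS}.

Let $\nu$ be small in terms of $d$, and put
\[
\sigma=16\sqrt d\,\nu,\qquad m=\lfloor10^{-4}/\sigma\rfloor,\qquad M=2^m,\qquad\eps=\exp(-M^{1/2}).
\]
Then $\sigma M\ge M^{3/4}$. We write $e(x)=e^{2\pi ix}$.

\subsection{One block of scales}
Define
\[
H(t)=\{\theta\in\R/\Z:\ \dist(2^k\theta,\Z)<t\text{ for some }0\le k<m\}.
\]
This set has measure at most $2tm$.

\begin{lemma}\label{l:block}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is a trigonometric polynomial $0\le w\le1$ of degree at most $M^2/8$ with $w\ge1-\eps$ on $H(\sigma)$ and $w\le\eps$ off $H(2\sigma)$.
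\item There is a subspace $\mathcal P\subset\C^{M^2}$ of codimension at most $M^2/64$ such that
\[
\Bigl|\sum_{0\le k<M^2}c_ke(k\theta)\Bigr|^2\le\eps\sum_k|c_k|^2\qquad\text{for }(c_k)\in\mathcal P,\ \theta\in H(2\sigma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $t=\sigma/M$, $L=\lceil2/t\rceil$, and $p=\lfloor M^2/(8L)\rfloor\ge\sigma M/20$. The trigonometric polynomial $(\sin\pi L\theta/\sin\pi\theta)^{2p}$ has degree at most $M^2/8$. It is at least $(2L/\pi)^{2p}$ for $|\theta|\le1/(2L)$ and at most $(2t)^{-2p}$ for $t\le|\theta|\le1/2$. Normalized to have integral $1$, it has mass at most $L4^{-p}\le\eps$ outside $[-t,t]$. Let $w$ be its convolution with $1_{H(3\sigma/2)}$.

(b) The set $H(2\sigma)$ is a union of fewer than $M$ arcs, each of length at least $8\sigma/M$, whose lengths sum to $4\sigma m$. Require $G(\theta)=\sum c_ke(k\theta)$ to vanish to order $s=\lceil20M^2\ell\rceil$ at the center of each arc, where $\ell$ is the length of the arc. This is at most $80\sigma mM^2+M\le M^2/64$ conditions. We have $|G^{(s)}|\le M(2\pi M^2)^s\|c\|_{\ell^2}$. By Taylor's theorem, on the arc
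\[
|G|\le M\frac{(\pi M^2\ell)^s}{s!}\|c\|_{\ell^2}\le M2^{-s}\|c\|_{\ell^2}.
\]
Since $s\ge160\sigma M$, this proves (b).
\end{proof}

\subsection{Counting dimensions}
Let $\mathcal A$ be the set of integers $0\le a<M/2$ such that
\[
(a\bmod2^k)\ge\sigma2^k\qquad\text{for all }k\le m\text{ with }\sigma2^k\ge1.
\]
Each $k$ excludes at most $2\sigma M$ integers, so $q:=|\mathcal A|\ge M/4$. Put
\[
Y_j=\Bigl\{\sum_{0\le i<j}a_iM^i:\ a_i\in\mathcal A\Bigr\}\subset[0,M^j/2).
\]
We define spaces $E_j$ of trigonometric polynomials with frequencies in $Y_j$. Let $E_0$ be the constants and let $E_1$ be spanned by $e(ax)$, $a\in\mathcal A$. For $j\ge1$, each $f\in\bigoplus_{a\in\mathcal A}e(aM^jx)E_j$ can be written uniquely as
\begin{equation}\label{e:expand}
f(x)=\sum_{0\le k<M^2}e(kM^{j-1}x)\,g_k(x),\qquad g_k\in E_{j-1}.
\end{equation}
Let $E_{j+1}$ consist of those $f$ for which $(g_k(x))_k\in\mathcal P$ for every $x$. Each equation defining $\mathcal P$ imposes at most $\dim E_{j-1}$ linear conditions on $f$. As $M^2/64\le q^2/4$,
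\[
\dim E_{j+1}\ge q\dim E_j-\tfrac14q^2\dim E_{j-1}.
\]
By induction $\dim E_{j+1}\ge\frac q2\dim E_j$, so every $E_j$ is nonzero. Define
\[
W_j(x)=\prod_{0\le i\le j-2}\bigl(1-w(M^ix)\bigr),\qquad A_j(f)=\int_0^1|f|^2W_j,
\]
where $W_0=W_1=1$.

\begin{lemma}\label{l:mass}
If $f\in E_n$, then $A_n(f)\ge(1-4\eps)^nA_0(f)$.
\end{lemma}

\begin{proof}
The degree of $W_i$ is at most $M^i/4$, and the frequencies in $E_j$ lie in $[0,M^j/2)$. So cross terms vanish in the following identity:
\begin{equation}\label{e:orth}
A_i\Bigl(\sum_ke(kM^jx)g_k\Bigr)=\sum_kA_i(g_k)\qquad\text{for }g_k\in E_j,\ i\le j.
\end{equation}
Let $j\ge1$ and let $f\in E_{j+1}$ be expanded as in \eqref{e:expand}. Use Lemma \ref{l:block}(b) if $M^{j-1}x\in H(2\sigma)$, and Lemma \ref{l:block}(a) otherwise. This gives
\[
|f(x)|^2w(M^{j-1}x)\le\eps|f(x)|^2+\eps\sum_k|g_k(x)|^2.
\]
Multiply by $W_j\le W_{j-1}$, integrate, and use \eqref{e:orth} to get
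\[
A_{j+1}(f)\ge A_j(f)-2\eps A_{j-1}(f).
\]
Any $f\in E_n$ with $n>j$ is a sum of terms $e(kM^{j+1}x)f_k$ with $f_k\in E_{j+1}$, so by \eqref{e:orth} it satisfies the same inequality. Since $A_1=A_0$, induction gives $A_{j+1}(f)\ge(1-4\eps)A_j(f)$ for all $j<n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:example}}
Let $n$ be large, $h=M^{-n}$, and $0\ne f\in E_n$. For shifts $t_0,\dots,t_n\in\R/\Z$ put
\begin{align*}
X&=\{x\in[0,1]:\ M^ix\notin H(\sigma)+t_i\text{ for }0\le i\le n\},\\
Y&=Y_n+[0,1/(2d)].
\end{align*}

\emph{Porosity.} For each $l\le mn$, the set $X$ misses intervals of radius $\sigma2^{-l}$ whose centers have spacing $2^{-l}$. Taking $2^{-l}<R\le2^{1-l}$ shows that $X$ is $\nu$-porous from scales $h$ to $1$, whatever the shifts.

We claim that $Y$ is $\sqrt d\,\nu$-porous from scales $1/d$ to $h^{-1}$. An interval of length $R\in(1/d,2]$ contains a point at distance at least $1/(4d)$ from $\Z+[0,1/(2d)]$, which suffices. For $2<R<h^{-1}$, choose $T=M^i2^k$ with $i<n$, $0\le k<m$, and $2T\le R<4T$. If $\sigma2^k\ge1$, then $Y$ misses $T\Z+(0,\sigma T)$ by the definition of $\mathcal A$. Otherwise we use that $Y$ misses $M^i\Z+(M^i/2,M^i)$, where $M^i/2>\sigma T/2$. In both cases every interval of length $R$ contains a gap of radius $\sigma T/4>\sqrt d\,\nu R$. This proves the claim.

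A segment of length $R$ in $\R^d$ has a coordinate projection of length at least $R/\sqrt d$. So $\Y=Y^d$ is $\nu$-porous on lines from scales $1$ to $h^{-1}$. Also $\X=X^d$ is $\nu$-porous on balls from scales $h$ to $1$.

\emph{Choice of shifts.} We choose the $t_i$ independently at random. For $i\le n-2$, let $t_i$ be $0$ with probability $1-2\eps$ and uniformly distributed otherwise. Let $t_{n-1}$ and $t_n$ be uniform. For $i\le n-2$, the probability that $\theta\notin H(\sigma)+t_i$ is always at least $\eps$, and it is at least $1-2\eps$ if $\theta\notin H(\sigma)$. In both cases it is at least $(1-2\eps)(1-w(\theta))$. Hence
\[
\mathbb P(x\in X)\ge\tfrac14(1-2\eps)^nW_n(x)\qquad\text{for }x\in[0,1].
\]
By Lemma \ref{l:mass}, some choice of shifts gives
\[
\int_X|f|^2\ge\tfrac14(1-6\eps)^n\int_0^1|f|^2.
\]

\emph{Conclusion.} Let $\hat\phi=1_{[0,1/(2d)]}$, so that $|\phi|\ge c_d$ on $[0,1]$. The Fourier transform of $f\phi$ is supported in $Y$, and $\|f\phi\|_2^2=(2d)^{-1}\int_0^1|f|^2$. The $d$-fold tensor power $F$ of $f\phi$ has $\supp\hat F\subset\Y$, and for large $n$
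\[
\|F1_\X\|_2\ge c_d(1-6\eps)^{nd/2}\|F\|_2\ge h^{d\eps}\|F\|_2.
\]
Finally, $d\eps=d\exp(-2^{m/2})\le\exp(-\exp(c_d/\nu))$. \qed

\end{document}
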